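\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\leb}{\operatorname{Leb}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Diff}{\operatorname{Diff}}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\begin{document}

\title[On the flexibility of Lyapunov exponents]{On the flexibility of Lyapunov exponents\\ for conservative diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37C40, 37D25, 37A25}
\keywords{Lyapunov exponents, flexibility, induced maps, non-uniform hyperbolicity}

\begin{abstract}
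We show that every compact connected manifold of dimension $d\ge2$ carries an ergodic volume preserving $C^\infty$ diffeomorphism whose Lyapunov exponents are any $d$ prescribed real numbers with zero sum. Repeated and vanishing exponents are allowed. This proves the general weak flexibility conjecture of Bochi, Katok and Rodriguez Hertz. We prescribe an induced map together with its mean return time, and we adjust the one exponent that cannot be computed by proving that it varies continuously.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the values that the Lyapunov exponents of a conservative system can take. These exponents measure the rates at which typical nearby orbits separate. Outside algebraic examples they can seldom be computed, and it is often hard even to decide whether they vanish.

Let $M$ be a compact connected smooth manifold of dimension $d\ge2$, with or without boundary, and let $m$ be a smooth volume on $M$ with $m(M)=1$. We write $\Diff^\infty_m(M)$ for the group of $C^\infty$ diffeomorphisms preserving $m$. If $f\in\Diff^\infty_m(M)$ is ergodic, the limits
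\[
\lambda_i(f)=\lim_{n\to\infty}\frac1n\log\big(\text{$i$-th singular value of }Df^n(x)\big)
\]
exist and are constant almost everywhere. The vector $\boldsymbol\lambda(f)=(\lambda_1(f),\dots,\lambda_d(f))$ is the \emph{Lyapunov spectrum} of $f$, and its entries add up to zero. Bochi, Katok and Rodriguez Hertz conjectured that there is no other restriction, whatever the manifold \cite[Conjecture~1.1]{BKR}. This \emph{weak flexibility conjecture} is the first problem stated in their account of Katok's flexibility program.

The zero spectrum was realized by Anosov and Katok \cite{AK,An}. Bernoulli diffeomorphisms were built on all surfaces by Katok \cite{K}, and on all manifolds by Brin, Feldman and Katok \cite{BFK}. Dolgopyat and Pesin \cite{DP} obtained examples without zero exponents on every manifold, and \cite{HPT} treats flows. These constructions do not prescribe the values of the exponents. In \cite{BKR} the conjecture is proved when $M$ is a torus and the spectrum is simple, by deforming Anosov maps with a dominated splitting into lines; see \cite{CS} for further deformations of such maps. As explained in \cite{BKR}, that method degenerates when two exponents meet. Moreover, most manifolds carry no dominated splitting.

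Here we prove the conjecture in full. As far as we know, the case of simple spectra was open on general manifolds, and the case of repeated exponents was open already on $\TT^3$.

Our starting point is the method by which Alves, Oliveira and Tahzibi \cite{AOT} proved the continuity of the SRB entropy. They observe that the exponents of a map are those of an induced map divided by the mean return time. They then prove continuity for the induced map, dominating its unbounded logarithmic derivative by a uniformly integrable function. We run this scheme backwards. We choose the induced map and its mean return time first, and build a diffeomorphism of $M$ around them. The induced map preserves a foliation by surfaces, so that $d-2$ exponents and the sum of the other two are known exactly. The remaining number is shown to vary continuously with a parameter, and is then fixed by the intermediate value theorem.

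Several ingredients have antecedents. Prescribing a return map by modifying a translation is the idea behind the plugins of Berger, Gourmelon and Helfter \cite{BGH}. Conservative flows on $\TT^3$ with designed dynamics appear in \cite{CSV,JZ}, and the use of flatness to pass to an arbitrary manifold goes back to \cite{K}. Expansion of fibre maps with folds was obtained from a fast base in \cite{V,BC}, and from noise in \cite{BXY}. In \cite{V,BC} the base dominates the fibre. We cannot afford this, since a fibre exponent may have to equal the largest exponent of the base. We replace domination by a count of Yomdin charts \cite{Y} for curves in the projective bundle, a tool also used in \cite{BCS,Bu}. Deducing continuity from large deviations follows the pattern of \cite{GS}, and our proof of ergodicity follows the general plan of \cite{O}.

\section{Statement of results}

We write $I=(0,1)$ and $\TT=\RR/\ZZ$. In the first two subsections $d\ge3$.

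\subsection{Induced maps}
Let $p=(p_k)$ be a finite probability vector with positive entries, and put $c_k=p_1+\dots+p_{k-1}$. Given $i\ne j$, the \emph{elementary baker map} $B^p_{ij}$ of the cube $I^n$ changes only the coordinates $q_i$ and $q_j$, according to
\[
(q_i,q_j)\mapsto\big((q_i-c_k)/p_k,\ c_k+p_kq_j\big)\qquad\text{if }c_k<q_i<c_{k+1}.
\]
A \emph{baker map} $B$ is a finite composition of such maps and of rotations $q_i\mapsto q_i+\text{const}\pmod 1$. We let it act either on $Q=I^{d-1}$ or, when $d\ge4$, on $Q=\TT\times I^{d-2}$, trivially on the circle. In both cases $u$ denotes the first coordinate of $q\in Q$.

The cuts of the successive factors divide $Q$ into finitely many open boxes, the \emph{pieces} of $B$. Let $Q_*$ be their union, and let $\delta(q)$ be the distance from $q\in Q_*$ to the boundary of its piece. A smooth function is \emph{moderate} if it and each of its derivatives are bounded by a constant times a power of $1/\delta(q)$. We put $\Delta_\ell=(\RR/\ell\ZZ)\times Q$, with Lebesgue measure.

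Given a function $\tau_0$ on $Q_*$ and $\ell\ge5$, we consider the following data.
\begin{enumerate}
\item[(r$_1$)] Roof: \emph{$\tau\colon Q_*\to[5\ell,\infty)$ is smooth, and equals a constant multiple of $\tau_0$ outside a compact subset of $Q_*$.}
\item[(r$_2$)] Kick: \emph{$h=h_2\circ h_1$, where $h_i$ is the time-one map of $\dot s=\partial_uH_i$, $\dot u=-\partial_sH_i$. Here $H_i(s,q)$ is smooth, has compact support in $(\RR/\ell\ZZ)\times Q_*$, and $|\partial_uH_i|<1/2$.}
\end{enumerate}
They define a volume preserving map of $\RR\times Q$, and hence of each $\Delta_{k\ell}$ with $k\ge1$, by
\begin{equation}\label{eq.F}
F(s,q)=\big(s_1-\tau(q_1),\,B(q_1)\big),\qquad (s_1,q_1)=h(s,q).
\end{equation}

\begin{maintheorem}\label{t.real}
For every baker map $B$ there is a moderate integrable function $\tau_0\colon Q_*\to[1,\infty)$ with the following property. Whenever (r$_1$) and (r$_2$) hold, some $f$ in the identity component of $\Diff^\infty_m(M)$ has $F\colon\Delta_\ell\to\Delta_\ell$ as a first return map. If $F$ is ergodic on $\Delta_\ell$, then $f$ is ergodic and
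\begin{equation}\label{eq.abramov}
\boldsymbol\lambda(f)=\frac{\ell}{\int\tau\,dq}\,\boldsymbol\lambda(F).
\end{equation}
If $F$ is ergodic on every $\Delta_{k\ell}$, then all positive powers of $f$ are ergodic. If $H_1=H_2=0$, then $f$ is the time-one map of a smooth flow preserving $m$.
\end{maintheorem}

This is proved in Section~\ref{s.real}. We shall apply it to the following baker maps. Let $\zeta\in\RR^n$ have zero sum, and let $T$ be large. For each pair with $\zeta_i>0>\zeta_j$, choose a probability vector $p$ of entropy
\[
H=T\zeta_i|\zeta_j|\Big/\sum_{\zeta_k>0}\zeta_k
\]
with all entries in $[e^{-H}/3,3e^{-H}]$. One can take $k$ entries $(1+\theta)/2k$ and $k$ entries $(1-\theta)/2k$, for suitable $k$ and $0\le\theta\le1/2$. Compose the corresponding maps $B^p_{ij}$ in any order. Then rotate the coordinates with $\zeta_i=0$ by angles which, together with $1$, are rationally independent. Call the result $B_{\zeta,T}$.

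This map is isomorphic to the product of a Bernoulli shift and an ergodic translation, so it is ergodic on $I^n$. Its derivative is diagonal. The $i$-th entry is within a factor $3^n$ of $e^{T\zeta_i}$, and the logarithm of this entry has mean exactly $T\zeta_i$.

\subsection{Continuity of exponents}\label{ss.model}
Let $\xi_1\ge\dots\ge\xi_d$ be nonzero numbers with zero sum and with $\xi_1+\xi_d\le0$. Then $\xi_2+\dots+\xi_{d-1}\ge0$, so $\xi_2>0$. Also $\xi_2+\xi_d\le0$. Write $q=(u,y,w)$ with $w\in I^{d-3}$. There are two cases.
\begin{itemize}
\item Case I: $\xi_2+\xi_d<0$. Take $Q=I^{d-1}$ and $\zeta=(\xi_2+\xi_d,\xi_1,\xi_3,\dots,\xi_{d-1})$.
\item Case II: $\xi_2+\xi_d=0$, which forces $d\ge4$. Take $Q=\TT\times I^{d-2}$ and $\zeta=(\xi_1,\xi_3,\dots,\xi_{d-1})$.
\end{itemize}
Let $B=B_{\zeta,T}$, and let $\tau_0$ be given by Theorem~\ref{t.real}. For small $\e,\eta,\delta_0>0$ put
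\[
K=e^{T\xi_1},\qquad \ell=\lceil K^2\rceil,\qquad t_0=\xi_2/\xi_1\le1,\qquad L=K^t\quad\text{with }|t-t_0|\le\eta,
\]
and take $P\in2\pi\ZZ$ with $K^{2\e}\le P\le2K^{2\e}$.

We need two cutoffs with values in $[0,1]$. The first, $\chi(q)$, is a product over the faces of the piece of $q$ of a function of the distance to the face. It vanishes where $\delta\le\delta_0$, equals $1$ where $\delta\ge2\delta_0$, and satisfies $|D^j\chi|\le C_j\delta_0^{-j}$. The second, $\chi_1(u)$, is identically $1$ in Case II. In Case I it vanishes within $K^{-\e}$ of $\{0,1\}$, equals $1$ at distance at least $2K^{-\e}$, and satisfies $|D^j\chi_1|\le C_jK^{j\e}$. Define
\begin{gather*}
H_1=-P^{-2}\chi\chi_1\big(\cos Pu+2\cos(Pu+Py)\big),\qquad H_2=P^{-2}\chi\chi_1\cos Ps,\\
\tau_t=\chi\cdot\big(n_t-LP^{-1}\sin Pu\big)+(1-\chi)\cdot5\ell\tau_0,
\end{gather*}
where the constant $n_t$ is determined by
\begin{equation}\label{eq.mean}
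\int\tau_t\,dq=\ell T.
\end{equation}
As $\delta_0\to0$ we have $n_t\to\ell T$ uniformly in $t$. So (r$_1$) and (r$_2$) hold for large $T$ and small $\delta_0$.

Let $F_t$ be the map \eqref{eq.F}. It commutes with $s\mapsto s+1$, so it acts on every $\Delta_k$, $k\ge1$. It preserves the foliation whose leaves are $\{(y,w)=\text{const}\}$. We write $A_t(x)$ for its derivative along the leaves, a $2\times2$ matrix in the coordinates $(s,u)$.

\begin{maintheorem}\label{t.model}
The constants $\e,\eta,T,\delta_0$ can be chosen so that the following holds for $|t-t_0|\le\eta$. The map $F_t$ is ergodic on $\Delta_k$ for every integer $k\ge1$. The largest Lyapunov exponent $\lambda(t)$ of the cocycle $A_t$ is continuous in $t$, and
\[
|\lambda(t)-t\log K|<\eta\log K.
\]
\end{maintheorem}

The proof occupies Sections~\ref{s.tail} to~\ref{s.erg}.

\subsection{Flexibility}
We can now state the main result, which is proved in Section~\ref{s.flex}.

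\begin{maintheorem}\label{t.flex}
Let $M$ be a compact connected manifold of dimension $d\ge2$, and let $\xi_1\ge\dots\ge\xi_d$ have zero sum. There is an ergodic $f\in\Diff^\infty_m(M)$ with $\boldsymbol\lambda(f)=(\xi_1,\dots,\xi_d)$. Moreover:
\begin{enumerate}
\item if no $\xi_i$ vanishes, then $f$ is Bernoulli;
\item if $d\ge3$, then $f$ lies in the identity component of $\Diff^\infty_m(M)$;
\item if $d\ge3$ and some $\xi_i$ vanishes, then $f$ is the time-one map of a smooth flow preserving $m$.
\end{enumerate}
\end{maintheorem}

Item (2) gives the strong flexibility conjecture \cite[Conjecture~1.2]{BKR} for the identity component when $d\ge3$. We do not treat the other components, nor the versions of the problem for Anosov maps.

An ergodic flow has a zero exponent along its orbits. By Pesin's formula \cite{P}, the metric entropy is the sum of the positive exponents. So Theorem~\ref{t.flex} has the following consequence.

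\begin{maincorollary}
Every positive number is the metric entropy of a Bernoulli element of $\Diff^\infty_m(M)$. If $d\ge3$, the spectra of smooth ergodic flows preserving $m$ are exactly the ordered vectors with zero sum and at least one zero entry.
\end{maincorollary}

\section{Realization of induced maps}\label{s.real}

In this section we prove Theorem~\ref{t.real}. We first build a flow with return map $B$. We describe a divergence free vector field by its flux form, and we make this form flat along the walls that separate the pieces.

Let $\mathcal N$ be the standard normal distribution function, $b(x)=\frac1{1-x}-\frac1x$, and $\Phi=\mathcal N\circ b$. Then $\Phi$ is a diffeomorphism of $I$, its derivative is flat at $0$ and $1$, and
\begin{equation}\label{eq.mills}
\Phi'\ge c\min\{\Phi,1-\Phi\}
\end{equation}
for some $c>0$. We let $\mathcal N$, $b$ and $\Phi$ act coordinatewise, and put $\omega_0=\Phi^*dq$, where $dq=dq_1\wedge\dots\wedge dq_n$. Fix a smooth $\vartheta\colon\RR\to[0,1]$ which is $0$ near $(-\infty,0]$ and $1$ near $[1,\infty)$.

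A \emph{block} for a piecewise affine map $B$ of $I^n$ consists of a smooth $n$-form $\omega$ on $[0,1]\times[0,1]^n$ and a smooth embedding $j(\sigma,q)=(\sigma,x(\sigma,q))$ of $[0,1]\times Q_*$ onto a full measure subset of $[0,1]\times I^n$, such that:
\begin{itemize}
\item $\omega$ equals $\omega_0$ near $\sigma=0,1$ and is flat along $[0,1]\times\partial I^n$;
\item $j^*\omega=dq$, and $\Phi(x(\sigma,q))$ equals $q$ near $\sigma=0$ and $B(q)$ near $\sigma=1$;
\item $x(\sigma,q)$ is moderate, and $\dist(x(\sigma,q),\partial I^n)\ge c\,\delta(q)^C$ for some $c,C>0$.
\end{itemize}

\begin{Lemma}\label{l.block}
Every baker map of $I^n$, $n\ge2$, has a block.
\end{Lemma}

\begin{proof}
Placing two blocks end to end and rescaling $\sigma$ gives a block for the composition. So it suffices to treat elementary baker maps and rotations.

We begin with the quarter turn $(q_i,q_j)\mapsto(q_j,1-q_i)$. Let $O_\sigma$ be the clockwise rotation of the $(i,j)$-plane by the angle $\vartheta(\sigma)\pi/2$. Define $x(\sigma,q)$ by $q=\mathcal N(O_\sigma^{-1}b(x))$, and let $\omega$ be the pull-back of $dq$ by this formula. Its coefficients are $e^{-|b(x)|^2/2}$ times polynomials in the $1/x_l$ and $1/(1-x_l)$, depending smoothly on $\sigma$. Hence $\omega$ is flat at the boundary. The last condition holds because $\mathcal N^{-1}$ is moderate, $b^{-1}$ has bounded derivatives, and $\dist(x,\partial I^n)\ge c/(1+|b(x)|)$.

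Next we split the cube into slabs along the coordinate $i$, according to a probability vector $p$. Let $a_k=\Phi^{-1}(c_k)$ and
\[
\Phi_p(x)=c_k+p_k\Phi\Big(\frac{x-a_k}{a_{k+1}-a_k}\Big)\qquad\text{for }a_k\le x\le a_{k+1}.
\]
This is a smooth function on $[0,1]$. Pull $dq$ back by
\[
q_i=(1-\vartheta(\sigma))\Phi(x_i)+\vartheta(\sigma)\Phi_p(x_i),\qquad q_l=\Phi(x_l)\quad(l\ne i).
\]
The resulting form is smooth, and flat along the boundary of the cube. By \eqref{eq.mills}, both $g=\Phi$ and $g=\Phi_p$ satisfy $g'\ge c(g-c_k)$ on the left half of $[a_k,a_{k+1}]$ and $g'\ge c(c_{k+1}-g)$ on the right half. These inequalities pass to convex combinations. Hence $\partial q_i/\partial x_i\ge c\,\delta(q)$, and the inverse $x(\sigma,q)$ is moderate. Since $q$ is a Lipschitz function of $x$, we also have $\dist(x,\partial I^n)\ge c\,\delta(q)$.

Near $\sigma=1$ the form on the $k$-th slab is $p_k$ times an affine copy of $\omega_0$. Continue it in each slab by $p_k$ times an affine copy of the block of a quarter turn, or of a half turn. These forms are flat along the walls, so they fit together smoothly. Then undo the splitting, by reversing $\sigma$ in the formula above.

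We obtain a block for the map which turns each slab $\{c_k<q_i<c_{k+1}\}$ in its own normalized affine coordinates. Follow it by the inverse turn of the whole cube. With quarter turns the result is
\[
(c_k+p_kz,\ q_j)\mapsto(c_k+p_kq_j,\ 1-z)\mapsto(z,\ c_k+p_kq_j),
\]
which is $B^p_{ij}$. With half turns and $p=(1-\theta,\theta)$ it is the rotation $q_i\mapsto q_i+\theta$.
\end{proof}

\begin{Lemma}\label{l.embed}
There is a diffeomorphism $\iota$ from $\TT\times Q$ onto an open full measure subset of the interior of $M$, such that each derivative of $\iota$ at $(\sigma,x)$, and of $\iota^{-1}$ at $\iota(\sigma,x)$, is bounded by a constant times a power of $1/\dist(x,\partial Q)$.
\end{Lemma}

\begin{proof}
The interior of $M$ contains an open set of full measure diffeomorphic to $\RR^d$; see \cite[\S1]{K}. For closed $M$ one may take the complement of a cut locus. Removing a codimension two subspace from $\RR^k$ leaves $\TT\times\RR^{k-1}$. Doing this once or twice, we get a diffeomorphism $\iota_0$ from $\TT\times Q$ onto an open set of full measure.

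Let $E_k(\varrho)<\infty$ be the supremum of the derivatives of order at most $k$ of $\iota_0^{\pm1}$ over the set $\{\dist(x,\partial Q)\ge\varrho\}$. Choose a smooth function $g$ on $[1,\infty)$ which decreases to $0$, has bounded derivatives, and satisfies $g'(z)\le-z^{-2}$. Take it to decrease so slowly that $E_k(g(z))\le e^z$ for each $k$ and all large $z$. For instance, add $1/z$ to a mollified, slowly decreasing step function.

Let $\Psi$ be an increasing diffeomorphism of $I$, symmetric about $1/2$, with $\Psi(x)=g(-\log x)$ near $0$. Then $\Psi^{(k)}(x)=O(x^{-k})$ near $0$, and $\Psi'$ is bounded away from zero. Also $E_k(\Psi(x))\le1/x$ for small $x$. So we may define $\iota$ by applying $\Psi$ to each interval coordinate and then applying $\iota_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.real}]
\emph{The flow.} Take a block for $B$ and identify $\sigma=0$ with $\sigma=1$. If $Q$ has a circle factor, take the wedge product with $du$. This gives a $(d-1)$-form $\omega$ on $\TT\times Q$, flat at the boundary. It is closed, because it is closed on a dense open set. By Lemma~\ref{l.embed}, $\iota_*\omega$ and all its derivatives tend to $0$ at the boundary of the image of $\iota$. Hence the vector field $X$ defined there by $i_Xm=\iota_*\omega$ extends by zero to a smooth divergence free vector field on $M$.

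In the coordinates $\iota\circ j$ we have $m=J\,d\sigma\,dq$, with $J>0$ moderate, and $X=J^{-1}\partial_\sigma$. So the return map to $\{\sigma=0\}$ is $B$, and the return time $\tau_0=\int_0^1J\,d\sigma$ is moderate and integrable. Near $\sigma=0$, the density $J$ is the Jacobian of $\iota$ divided by $\prod\Phi'(x_l)$. It is bounded below there, by Lemma~\ref{l.embed} and the flatness of $\Phi'$. Multiplying $X$ by a constant, we may assume that $\tau_0\ge1$.

\emph{The roof.} Let $\tau$ satisfy (r$_1$). After another rescaling of $X$, the return time $\tau_1$ agrees with $\tau$ outside a compact subset of $Q_*$. In flow coordinates $\{0\le s<\tau_1(q)\}$ put
\[
\rho(s,q)=1+\big(\tau(q)/\tau_1(q)-1\big)\,g_0\big(s/\tau_1(q)\big),
\]
where $g_0\ge0$ is smooth, has compact support in $I$, and has integral $1$. If $\sup g_0$ is close enough to $1$, then $\rho$ extends to a smooth positive function on $M$. The field $X/\rho$ preserves $\rho m$ and has return time $\tau$.

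By Moser's theorem \cite{Mo,Ba}, a diffeomorphism of $M$ takes $\rho m$ to a multiple of $m$. We thus obtain a flow $X^s$ preserving $m$, and flow coordinates $\{(s,q):q\in Q_*,\ 0\le s<\tau(q)\}$ on a set of full measure, in which $m=ds\,dq/\int\tau$.

\emph{The kick.} Define $\Theta$ on $\RR\times Q_*$ as $h$ was defined, but with the Hamiltonians $\vartheta(s-2\ell)H_i$. It preserves volume and changes $s$ by less than $1$. It is the identity for $s\le2\ell$ and equals $h$ for $s\ge2\ell+2$. Let $\Sigma(s,q)=(s+\ell,q)$, which commutes with $h$. Then $g=\Sigma^{-1}\Theta\Sigma\Theta^{-1}$ has compact support in $[\ell,2\ell+3]\times Q_*$, so it defines an element of $\Diff^\infty_m(M)$. Put $f=X^\ell\circ g$. Scaling the Hamiltonians and the time joins $f$ to the identity.

On $\{0\le s<4\ell\}$ we have $f=\Theta\Sigma\Theta^{-1}$. So for $x\in\Delta=[0,\ell)\times Q_*$ we get $f^3(x)=\Theta\Sigma^3(x)=\Sigma^3h(x)$. The orbit then follows the flow until it crosses the roof and reenters $\Delta$. If $R(x)$ is the first return time, this gives
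\[
f^{R(x)}(x)=\Sigma^{R(x)}F(x).
\]
Hence the first return map is $F$ modulo $\ell$. Almost every orbit meets $\Delta$, so ergodicity passes from $F$ to $f$. The same identity shows that $F$ on $\Delta_{k\ell}$ is the extension of the return map by the cocycle $-R\bmod k$. An eigenfunction of $f$ whose eigenvalue is a $k$-th root of unity other than $1$ would give a nonconstant invariant function of this extension. This proves the assertion on powers.

Finally, $\log\|DF^{\pm1}\|$ is integrable, since $\tau$ is moderate. Orbits recur to compact sets on which the flow coordinates have bounded distortion, so $\boldsymbol\lambda(F)$ may be computed with the metric of $M$. By Kac's formula, the mean return time is $1/m(\Delta)=\int\tau/\ell$. As in \cite[Lemma~4.1]{AOT}, Birkhoff's theorem applied to $R$ now gives \eqref{eq.abramov}.
\end{proof}

\section{Tail estimates}\label{s.tail}

The aim of this section is to show that the cocycle of Subsection~\ref{ss.model} expands at nearly its maximal rate, outside sets that are small uniformly in $t$. We drop the index $t$ and work on $\Delta_1$, using the real coordinate $s$ when convenient.

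Where the cutoffs equal $1$, the map $F$ is given over a piece $R$ by
\begin{equation}\label{eq.FR}
\begin{gathered}
F_R(s,u,y,w)=\big(s_1+LP^{-1}\sin Pu_1-n_t,\ B_R(u_1,y,w)\big),\\
s_1=s+P^{-1}\alpha(Pu,Py),\qquad u_1=u+P^{-1}\sin Ps_1 .
\end{gathered}
\end{equation}
Here $\alpha(U,Y)=\sin U+2\sin(U+Y)$, and $B_R$ is the affine extension of $B|_R$. We regard $F_R$ as defined on all of $\RR^d$. The piece of a point depends only on $(y,w)$, and $0<\det A\le1$ everywhere. Fix $C_0\ge4$, depending only on $\xi$, such that $DF_R$, its inverse and $D^2F_R$ are bounded by $K^{C_0}$ for all $t\le2$, $\e\le1/2$ and large $T$.

\emph{Choice of constants.} Let $a\le1$ be the smallest of the numbers $t_0$ and $|\zeta_i|/\xi_1$, and put $\e=a/(1000d)$. Lemma~\ref{l.sub} below gives an absolute constant $\beta$. Section~\ref{s.erg} uses an integer $N$ which depends only on $a$, $d$ and $C_0$. Choose $\kappa>0$, $\eta$ and $r$ with
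\[
(C_0+5)\kappa\le\e/2,\qquad 3\kappa(2N+1)<1/2,\qquad \eta=\beta\e\kappa/7,\qquad r=\lceil4C_0/\eta\rceil .
\]
Then $T$ is taken large, and finally $\delta_0$ small. The letters $C,c$ and the symbol $O(\cdot)$ refer to constants independent of $T$, $t$ and $\delta_0$. Note that $K^{a-\eta}\le L\le K^{1+\eta}$, and that every side of every piece has length at least $c/K$.

We call $x=(s,q)$ \emph{regular} if $\delta(q)>K^{-3}$ and, in Case I, $3K^{-\e}\le u\le1-3K^{-\e}$. Otherwise $x$ is \emph{singular}. Within distance $K^{-3}/2$ of a regular point we have $F=F_R$. For a unit vector $v\in\RR^2$ put
\[
\hat F(x,v)=\big(F(x),\,A(x)v/|A(x)v|\big).
\]
Let $Q_0$ be the cube on which $B$ acts ergodically. It is $Q$ in Case I, and $I^{d-2}$ in Case II.

The next lemma bounds the derivatives at singular points by a function whose law does not depend on $t$. This function plays the role that the return time has in \cite[Lemma~5.3]{AOT}.

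\begin{Lemma}\label{l.cost}
There is a function $\Lambda\colon Q_0\to\{0,1,2,\dots\}$, independent of $t$, with $\int\Lambda\le1$, and there is a measure preserving map $\pi=\pi_t\colon\Delta_1\to Q_0$ with $\pi\circ F=B\circ\pi$, such that for almost every $x$:
\begin{enumerate}
\item $x$ and $\pi x$ have the same coordinates $(y,w)$, and in Case I their $u$-coordinates differ by at most $1/P$;
\item if $x$ is singular and $\Lambda=\Lambda(\pi x)$, then $\Lambda\ge\log K$. The ball of radius $e^{-\Lambda}$ about $x$ lies over one piece. Over this ball, $(DF)^{-1}$ and the derivatives of $\hat F$ of orders $1,\dots,r$ are bounded by $e^\Lambda$.
\end{enumerate}
\end{Lemma}

\begin{proof}
In Case II take $\pi x=(y,w)$. In Case I let $q_{-n}$ be the $Q$-coordinate of $F^{-n}x$, and put $\pi x=\lim B^n(q_{-n})$. The limit exists, because the $B$-orbit of $q_{-n}$ visits the same pieces as the $F$-orbit of $F^{-n}x$, and $B$ contracts $u$. As a limit of measure preserving maps, $\pi$ preserves measure. Clearly $\pi F=B\pi$.

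Let $u$ and $\bar u$ be the $u$-coordinates along these two orbits. The map $h$ changes $u$ by at most $1/P$, and $B$ contracts $u$ by a factor less than $1/2$. This gives (1). Moreover $h$ fixes the points with $u\notin(K^{-\e},1-K^{-\e})$. So the inequalities $u\ge K^{-\e}\bar u$ and $1-u\ge K^{-\e}(1-\bar u)$ are preserved when $h$ is applied to the first orbit. They are also preserved when a branch of $B$ is applied to both. Hence $\delta(q)\ge K^{-\e}\delta(\pi x)$, and this is trivially true in Case II.

It follows that, for singular $x$, the point $\pi x$ lies in the set $\mathcal Z$ where $\delta\le K^{-2}$ or, in Case I, $u$ is within $4K^{-\e}$ of $\{0,1\}$.

On the support of $\chi_1$ the cutoff $\chi$ does not depend on $u$, so it enters the two Hamiltonian flows only as a parameter. In the variables $(Ps,Pu,Py)$ and this parameter, the vector fields have derivatives bounded independently of $K$. Now consider the ball of radius $\delta(q)/2$ about $x$. If $\delta(q)\ge4\delta_0$, then $\chi=1$ on the ball and along its trajectories, and the derivatives in (2) are at most $K^C$. Otherwise they are at most $(C'/\delta(q))^{C'}$, because $\tau_0$ is moderate. Here $C'$ may depend on $T$, but not on $t$ or $\delta_0$. Thus (2) holds with
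\[
\Lambda=\lceil C\log(K/\delta)\rceil\,\mathbf 1_{\mathcal Z}+\lceil C'\log(C'K/\delta)\rceil\,\mathbf 1_{\{\delta<4K\delta_0\}} .
\]
Since $\leb\{\delta\le\sigma\}\le CK\sigma$, the first term has integral $O(K^{-\e}\log K)$. For fixed $T$, the integral of the second term tends to $0$ with $\delta_0$.
\end{proof}

We call $\Lambda(\pi x)$ the \emph{cost} of $x$, and we discard an invariant null set outside which the lemma holds. Put
\[
\Xi(S,U,Y)=\sin\big(U+\sin(S+\alpha(U,Y))\big),\qquad G(Z,v)=v_1\partial_S\Xi(Z)+v_2\partial_U\Xi(Z),
\]
and write $Px$ for $(Ps,Pu,Py)$. By \eqref{eq.FR}, for regular $x$ and unit $v$,
\begin{equation}\label{eq.A}
A(x)v=\big(L\,G(Px,v)+O(1),\ O(1)\big).
\end{equation}

\begin{Lemma}\label{l.sub}
There are absolute constants $C>0$ and $0<\beta\le1/2$ such that, for all $Z,E\in\RR^3$ with $1/2\le|E|\le2$, all unit $v$ and all $\sigma>0$,
\[
\leb\{\theta\in[0,1]:|G(Z+\theta E,v)|\le\sigma\}\le C\sigma^\beta .
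\]
\end{Lemma}

\begin{proof}
Let $S_1=S+\alpha(U,Y)$ and $U_1=U+\sin S_1$. Then
\[
G=\cos U_1\cdot\big[v_2+(v_1+v_2\,\partial_U\alpha)\cos S_1\big].
\]
Along the line $Z+\theta E$ all these are entire functions of $\theta$. We claim that $G$ is not identically zero.

Suppose that $S_1$ is constant. Then $S$ is bounded for real $\theta$, hence constant, and so $\alpha$ is constant. The two terms of $\alpha$ have different amplitudes, so $U+Y$ and $U$ are constant. This contradicts $E\neq0$. If $U_1$ were constant, then $U$ and $S_1$ would be constant too. Thus neither $S_1$ nor $U_1$ is constant.

It remains to exclude that the bracket vanishes identically. If $v_2=0$, this would give $\cos S_1\equiv0$. If $v_2\ne0$, then $\cos S_1$ would have no complex zeros, and $S_1$ would be constant by Picard's theorem. The claim follows.

Since $G$ is periodic in $Z$, compactness gives $k\ge2$ and $c>0$ such that $\sum_{j\le k}|\partial_\theta^jG|\ge c$ for all the lines and vectors considered. So $[0,1]$ splits into boundedly many intervals, on each of which one derivative of order at most $k$ is bounded away from zero. Van der Corput's sublevel set estimate gives the result with $\beta=1/k$.
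\end{proof}

Let $x$ be regular. We call the pair $(x,v)$ \emph{good} if
\[
|G(Px,v)|\ge K^{-\e}\quad\text{and}\quad|\partial_S\Xi(Px)|\ge K^{-\e},
\]
and \emph{bad} otherwise. Note that $\partial_S\Xi=G(\cdot,\partial_s)$, where $\partial_s=(1,0)$. An \emph{arc} is a $C^r$ map $\gamma=(x,v)\colon[0,1]\to\RR^d\times S^1$ whose $w$-component is constant and which satisfies $|D^j\gamma|\le1$ for $1\le j\le r$. Restrictions to subintervals are always reparametrized affinely by $[0,1]$.

\begin{Lemma}\label{l.step}
Let $\mathcal E$ be a set of points of an arc which are all good, or all bad, or all singular with the same cost $\Lambda$. There is a list of pairs $(\gamma',R)$, each made of an arc and a piece, such that for every $z\in\mathcal E$ some pair has $z$ over $R$ and $\hat F(z)$ on $\gamma'$. In the three cases the length of the list is at most
\[
K^{1+3\eta},\qquad K^{1+3\eta-\beta\e},\qquad Ke^{\Lambda}.
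\]
\end{Lemma}

\begin{proof}
In the singular case, cut $[0,1]$ into $\lceil Ce^\Lambda\rceil$ equal intervals. By Lemma~\ref{l.cost} and the chain rule, $\hat F\circ\gamma$ is an arc on each interval that contains a parameter of $\mathcal E$.

In the other two cases put $N_0=K^{1+2\eta}$. We first cover the parameters of $\mathcal E$ by intervals on which
\begin{equation}\label{eq.short}
|D^jx|\le2/N_0\qquad(1\le j\le r).
\end{equation}
In the good case we use $\lceil N_0\rceil$ equal intervals. We claim that $CN_0K^{-\beta\e}$ intervals are enough in the bad case. Cut $[0,1]$ into $\lceil P^{1/4}\rceil$ equal intervals $J$. Let $\nu\le1$ be the minimum of $|x'|$ on $J$, in the original parameter, so that $|x'|\le\nu+P^{-1/4}$ on $J$.

If $\nu\le P^{-1/4}$, cut $J$ into intervals of length between $P^{1/4}/2N_0$ and $P^{1/4}/N_0$. They satisfy \eqref{eq.short}. Summing over all such $J$, their number is at most $2N_0P^{-1/4}\le2N_0K^{-\beta\e}$.

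If $\nu>P^{-1/4}$, cut $J$ into intervals $J'$ of length between $1/(2\nu P)$ and $1/(\nu P)$. On $J'$, Taylor's formula gives
\[
Px(\theta)=Z+\theta E+O(P^{-1/2}),\qquad v(\theta)=v_0+O(P^{-1/2}),\qquad 1/2\le|E|\le2 .
\]
Recall that $P^{-1/2}\le K^{-\e}$. Cut $J'$ into intervals of original length between $1/2N_0$ and $1/N_0$. If one of them contains a bad parameter, then $G(Z+\theta E,v_0)$ or $G(Z+\theta E,\partial_s)$ is $O(K^{-\e})$ throughout it. By Lemma~\ref{l.sub}, such intervals fill a proportion $O(K^{-\beta\e})$ of $J'$. This proves the claim.

Now take an interval satisfying \eqref{eq.short}. On it $w$ is constant and $y$ varies by at most $2/N_0$, so it meets at most two pieces. Let $R$ be one of them. By \eqref{eq.FR}, the derivatives of $F_R\circ x$ of orders $1,\dots,r$ are $O(\max\{K,L\}/N_0)$, hence at most $1$. Its $w$-component is constant.

It remains to control the direction. Let $V(\theta)$ be the image of $v(\theta)$ under the leafwise derivative of $F_R$. Then $|V|\ge K^{-C_0}$, and $|D^jV|\le CL\le K^{C_0}$ for $j\le r$. Cut the interval into $\lceil(4K^{2C_0})^{1/r}\rceil$ equal parts. On each part, $V$ differs from a polynomial $p$ of degree less than $r$ by at most $K^{-C_0}/4$, and so do its first $r$ derivatives.

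Unless $|p|$ is constant, cut again at the points where $|p|$ is an integer power of $2$. This gives $O(\log K)$ intervals, on each of which $\mu\le|p|\le2\mu$ for some $\mu\ge\frac34K^{-C_0}$. All norms on polynomials of degree less than $r$ are equivalent. So on each of these intervals $V/\mu$ has derivatives $O(1)$ and norm at least $2/3$, and $V/|V|$ has derivatives $O(1)$. After a last cut into $O(1)$ parts, $(F_R\circ x,V/|V|)$ is an arc. These cuts multiply the count by $O(K^{\eta/2}\log K)$, which proves the lemma.
\end{proof}

Let $b_n(x)$ be the number of bad pairs among $\hat F^j(x,\partial_s)$, $0\le j<n$, and let $\Lambda_n(x)=\sum_{j<n}\Lambda(\pi F^jx)$. We define the \emph{tail set}
\[
\Gamma_n=\{x\in\Delta_1:\ b_n(x)\ge\kappa n\ \text{ or }\ \Lambda_n(x)>\eta n\log K\}.
\]

\begin{Proposition}\label{p.tail}
If $x\notin\Gamma_n$, then
\begin{equation}\label{eq.growth}
|A^n(x)\partial_s|\ge K^{(t-2\e)n}\ge K^{3an/4}.
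\end{equation}
The measures of $\bigcup_{n\ge n_0}\Gamma_n$ and $\bigcup_{n\ge n_0}F^n(\Gamma_n)$ tend to $0$ as $n_0\to\infty$, uniformly in $t$. For $n_0=1$ they tend to $0$ as $T\to\infty$, uniformly in $t$.
\end{Proposition}

\begin{proof}
Let $x\notin\Gamma_n$. Among the first $n$ steps, fewer than $\kappa n$ are bad and at most $\eta n$ are singular. By \eqref{eq.A}, a good step expands by at least $LK^{-\e}/2\ge K^{t-3\e/2}$. A bad step multiplies the length by at least $K^{-C_0}$, and all singular steps together by at least $K^{-\eta n}$. Since $t\le2$ and $\eta\le\kappa$, the product is at least $K^{(t-3\e/2-(C_0+5)\kappa)n}$. This gives \eqref{eq.growth}.

Next we prove that
\begin{equation}\label{eq.ld}
\leb\{b_n\ge\kappa n,\ \Lambda_n\le\eta n\log K\}\le K^{-\eta n}.
\end{equation}
Fix $s,u,w$, and consider the arc $y\mapsto((s,u,y,w),\partial_s)$. For each of its points in the set \eqref{eq.ld}, record which of the $n$ steps are good, bad or singular, and the costs of the singular ones. There are at most $3^n2^{n+\eta n\log K}\le6^nK^{\eta n}$ records.

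Fix a record and apply Lemma~\ref{l.step} $n$ times, labelling each arc by the pieces met so far. This shows that the points with that record follow at most
\[
K^{(1+3\eta)n}\,K^{-\beta\e\kappa n}\,K^{\eta n}
\]
different sequences of $n$ pieces. The values of $y$ that follow one sequence lie in an interval of length at most $(C/K)^n$. The total length is therefore at most $(6C)^nK^{(5\eta-\beta\e\kappa)n}\le K^{-\eta n}$. Fubini's theorem gives \eqref{eq.ld}.

Finally, $\Lambda_n(x)$ and $\Lambda_n(F^{-n}x)$ are the forward and backward Birkhoff sums of $\Lambda$ under $B$ at $\pi x$. The law of these sequences does not depend on $t$, and $\int\Lambda\le1<\eta\log K$. So the two assertions follow from \eqref{eq.ld}, together with Birkhoff's theorem and the maximal ergodic inequality for $B$.
\end{proof}

\section{Continuity of exponents}\label{s.cont}

Here we construct an invariant line field in the leaves and study its exponent. We use the argument of \cite[\S5]{AOT}: quantities defined in finite time are continuous, and uniform integrability controls the rest. Lines are represented by unit vectors.

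\begin{Proposition}\label{p.cont}
For each $t$ there is a measurable $A_t$-invariant line field $v^t$ on $\Delta_1$ such that $\lambda(t)=\int\log|A_tv^t|\,dx$ is continuous in $t$ and satisfies $|\lambda(t)-t\log K|<\eta\log K$.
\end{Proposition}

\begin{proof}
Write $x_j=F^jx$, and let $v_n^t(x)$ be the direction of $A^n(x_{-n})\partial_s$. Suppose that $x\notin F^n(\Gamma_n)\cup F^{n+1}(\Gamma_{n+1})$. Since $\det A\le1$, estimate \eqref{eq.growth} gives
\begin{equation}\label{eq.angle}
\sin\angle(v^t_n,v^t_{n+1})\le\frac{\|A(x_{-n-1})\|}{|A^n(x_{-n})\partial_s|\,|A^{n+1}(x_{-n-1})\partial_s|}
\le K^{C_0+\eta(n+1)-3an/2}\le K^{C_0+1-an}.
\end{equation}
By Proposition~\ref{p.tail}, $v^t_n$ converges almost everywhere to an invariant line field $v^t$, and it converges in measure uniformly in $t$.

The map $F_t^{-1}$ and its derivative are jointly continuous in $(t,x)$ for $x$ over $B(Q_*)$. So each $v_n^t$ depends continuously on $t$ in measure. The same then holds for $v^t$ and for $\log|A_tv^t|$. Moreover
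\begin{equation}\label{eq.dom}
\big|\log|A_tv^t|\big|\le C_0\log K+\Lambda\circ\pi_t .
\end{equation}
The right hand side is integrable, and its law does not depend on $t$. The family is thus uniformly integrable, and $\lambda(t)$ is continuous.

By \eqref{eq.A} and Lemma~\ref{l.cost} we have $\lambda(t)\le\log(CL)+1<(t+\eta)\log K$. For the lower bound, fix $n_1\ge(C_0+2)/a$ independent of $T$. Let $\mathcal G$ be the set of $x\notin\bigcup_{n\ge1}F^n(\Gamma_n)$ such that, for $0\le j\le n_1$, the point $x_{-j}$ is regular and $|\partial_S\Xi(Px_{-j})|\ge K^{-\eta/2}$. The map $F$ preserves Lebesgue measure, and $Px$ is uniformly distributed modulo $2\pi$. Together with Proposition~\ref{p.tail}, this shows that $\leb(\mathcal G)\to1$ as $T\to\infty$, uniformly in $t$.

Let $x\in\mathcal G$. By \eqref{eq.A} and induction, the first $n_1$ images of the vector $\partial_s$ at $x_{-n_1}$ have slope $O(K^{\eta/2}/L)$. Summing \eqref{eq.angle} over $n\ge n_1$, we get $\angle(v^t(x),\partial_s)\le K^{-a/2}$. Hence $|A(x)v^t(x)|\ge LK^{-\eta/2}/4$. Using \eqref{eq.dom} outside $\mathcal G$, we conclude that $\lambda(t)\ge(t-\eta/2-o(1))\log K$ as $T\to\infty$.
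\end{proof}

Once $F_t$ is known to be ergodic, $\lambda(t)$ is a Lyapunov exponent of $A_t$. It is the largest one, because it is positive and $\det A_t\le1$. So only ergodicity is missing from Theorem~\ref{t.model}.

\section{Ergodicity}\label{s.erg}

Fix $t$ and $k\ge1$. We shall find points with invariant manifolds of definite size in every ergodic component of $F$ on $\Delta_k$, and then connect these manifolds.

Almost every point lies in only finitely many $\Gamma_n$. So the largest exponent of $A$ is at least $(t-2\e)\log K$ almost everywhere, and the other one is negative. The exponents transverse to the leaves are $T\xi_1,T\xi_3,\dots,T\xi_{d-1}$. Thus $F$ has no zero exponents.

The first two derivatives of $F^{\pm1}$ are bounded by a power of the inverse distance to finitely many hypersurfaces. Hence Pesin theory applies, in the form given by Katok and Strelcyn \cite[Parts I and II]{KS}. Call a point \emph{generic} for an invariant set $\mathcal A$ if its forward averages of continuous functions converge to the means over $\mathcal A$. We use the following consequences of that theory.
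\begin{enumerate}
\item[(p$_1$)] Up to a null set, $\Delta_k$ is a countable union of ergodic components of positive measure.
\item[(p$_2$)] For almost every $x$ in a component $\mathcal A$, almost every point of the unstable manifold $W^u(x)$ is generic for $\mathcal A$.
\item[(p$_3$)] If a $C^1$ disc of complementary dimension meets $W^s(x)$ transversally for all $x$ in a set of positive measure, then the intersection points have positive measure in the disc.
\end{enumerate}

\subsection{Boxes}
Write $z=(z^+,z^-)$. Here $z^+$ consists of $s$ and the coordinates expanded by $B$, while $z^-$ consists of $u$ and the contracted coordinates of $w$. In this section $|\cdot|$ is the maximum norm, and
\[
\|v\|=\max\{|v^+|,K^{2\e}|v^-|\},\qquad D(x)=\{z:\|z-x\|\le K^{-5\e}\}.
\]
A vector is \emph{horizontal} if $K^{2\e}|v^-|\le|v^+|$, and \emph{vertical} otherwise. A \emph{horizontal graph} in $D(x)$ is a subset of $D(x)$ which is the graph of a $C^1$ function $z^-=g(z^+)$, defined on the whole ball $|z^+-x^+|\le K^{-5\e}$, with Lipschitz constant at most $K^{-2\e}$.

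A point $x$ over a piece is \emph{tame} if $|\partial_S\Xi(Px)|\ge K^{-\e}/2$ and each of its interval coordinates is at distance at least $5K^{-\e}$ from $\{0,1\}$. Let $\Omega$ be the set of tame points with $|\partial_S\Xi(Px)|\ge K^{-\e}$.

Suppose that $x$ is tame and lies over $R$, that $x'$ is tame, and that $z\in D(x)$ and $F_R(z)\in D(x')$. Then $z$ lies over $R$ at distance at least $cK^{-1-\e}$ from its boundary, and $z$ is regular. So $F(z)=F_R(z)$. For the same reason, $x$ is regular whenever $x$ and $F(x)$ are tame.

\begin{Lemma}\label{l.cone}
Let $x$ be tame and lie over $R$. Let $z,\tilde z\in D(x)$, and put $v=z-\tilde z$ and $v'=F_R(z)-F_R(\tilde z)$.
\begin{enumerate}
\item If $v$ is horizontal, then $|v'^+|\ge K^{a/2}|v^+|$ and $|v'^-|\le K^{-a/2}|v'^+|$.
\item If $v'$ is vertical, then $v$ is vertical and $\|v'\|\le K^{-a/2}\|v\|$.
\end{enumerate}
The same holds for a tangent vector $v$ and $v'=DF_R(z)v$.
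\end{Lemma}

\begin{proof}
On $D(x)$ we have $|Pz-Px|\le2K^{-3\e}$. So $\partial_S\Xi=\cos Pu_1\cos Ps_1$ has modulus at least $K^{-\e}/4$ there, and so does $\cos Pu_1$. The mean value theorem and \eqref{eq.FR} give $|v'^-|\le C|v|$ and
\begin{align}
|v'_s|&\ge L\big(K^{-\e}|v_s|/4-C|v_u|-C|v_y|\big)-C|v|,\label{eq.vs}\\
|v'_u|&\le4K^{\e}L^{-1}\big(|v_s'|+C|v|\big).\label{eq.vu}
\end{align}
Let $v$ be horizontal. If a coordinate of $v$ expanded by $B$ has modulus at least $K^{-2\e}|v^+|$, then $|v'^+|\ge cK^{a-2\e}|v^+|$. Otherwise $|v_s|=|v^+|$ and $|v_u|,|v_y|\le K^{-2\e}|v_s|$, and \eqref{eq.vs} gives $|v'_s|\ge LK^{-\e}|v^+|/8$. In both cases $|v'^+|\ge K^{a-3\e}|v^+|$, and (1) follows.

If $v'$ is vertical, then $v$ is vertical by (1). By \eqref{eq.vu},
\[
\|v'\|=K^{2\e}|v'^-|\le CK^{3\e}L^{-1}\big(\|v'\|+\|v\|\big)+CK^{2\e-a}\|v\|,
\]
and (2) follows.
\end{proof}

Let $x$ and $x'$ be tame, with $x$ over $R$. We write $x\to x'$ if $|F_R(x)^--x'^-|\le K^{-8\e}$ and the real $s$-coordinates of $F_R(x)$ and $x'$ differ by at most $2$. We write $x+j$ for the translate of $x$ by $j$ in the coordinate $s$.

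\begin{Lemma}\label{l.graph}
If $x\to x'$ and $W$ is a horizontal graph in $D(x)$, then $F(W)$ contains a horizontal graph in $D(x')$ with Lipschitz constant at most $K^{-a/2}$.
\end{Lemma}

\begin{proof}
Given $z'^+$ with $|z'^+-x'^+|\le K^{-5\e}$, we solve $F_R(z)^+=z'^+$ for $z\in W$. The coordinates of $z$ expanded by $B$ are determined by $B_R$, and they lie within $CK^{-a}$ of those of $x$. Fix them and let $s$ vary along $W$. By \eqref{eq.vs}, the $s$-coordinate of $F_R(z)$ is monotone, with speed at least $LK^{-\e}/8$. When $z$ has the same $s$-coordinate as $x$, it misses its target by $O(LK^{-7\e})$. So there is a unique solution, and it has $|z^+-x^+|=O(K^{-6\e})$.

By \eqref{eq.vu} and the contraction of $B$, we have $|F_R(z)^--F_R(x)^-|\le K^{-a/2}$. Hence $F_R(z)\in D(x')$, and so $F(z)=F_R(z)$. Lemma~\ref{l.cone}(1) and the inverse function theorem complete the proof.
\end{proof}

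\begin{Lemma}\label{l.chain}
Suppose that $x$, $F(x)$, $F^{-1}(x')$ and $x'$ belong to $\Omega$. For two consecutive integers $j$ there is a chain $x\to x_1\to\dots\to x_n\to x'+j$.
\end{Lemma}

\begin{proof}
Tameness is unchanged by integer translations. So the condition on $s$ can always be met, and at the last step it can be met for two consecutive integers. We give every $x_i$ the $B$-expanded coordinates of $F^{-1}(x')$, and we put $x_1^-=F(x)^-$. The choice of $s$ then lets us prescribe $S_1=Ps_1$ modulo $2\pi$. If $|\sin S_1|\le1/2$ and $|\cos(Pu+\sin S_1)|\ge K^{-\e}$, the point is tame.

In Case I take $n=1$ and any such $S_1$. The branch of $B$ involved contracts all the coordinates in $z^-$, and it sends them within $CK^{-a}$ of $x'^-$.

In Case II this argument applies to the contracted coordinates of $w$, which we take equal to those of $x'$ for $i\ge2$. It remains to move $u$. Let $u'$ be the $u$-coordinate of $x'$. Since $F^{-1}(x')\in\Omega$, we have $|\cos Pu'|\ge K^{-\e}$. Let $U^{(1)}$ be the value of $Pu$ at $x_1$. Choose $U^{(2)},\dots,U^{(n+1)}=Pu'$ with steps of size at most $1/2$ and with $|\cos U^{(i)}|\ge K^{-\e}$ for $i\ge2$. At $x_i$ take $Pu=U^{(i)}$ and $\sin S_1=U^{(i+1)}-U^{(i)}$.
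\end{proof}

\subsection{Invariant manifolds}
Let $e(x)$ be a unit vector in the Oseledets line of the largest exponent of $A$. Take $C\ge1$ with $\|A\|\le CL$ at regular points, and define
\[
\varphi(x)=\log\frac{CL}{|A(x)e(x)|}+2\Lambda(\pi x).
\]
Then $\varphi\ge\Lambda\circ\pi\ge0$ and $\log|Ae|\ge\log L-\varphi$. We call $x$ \emph{special} if $F^jx\in\Omega$ for $|j|\le N$ and
\begin{equation}\label{eq.special}
\sum_{|j|\le n}\varphi(F^jx)\le24\e(n+1)\log K\qquad\text{for all }n\ge0.
\end{equation}

\begin{Lemma}\label{l.special}
The special points have positive measure in every ergodic component.
\end{Lemma}

\begin{proof}
By \eqref{eq.growth} and the ergodicity of $B$, the mean of $\varphi$ on a component is at most $2\e\log K+O(1)\le3\e\log K$. The maximal ergodic inequality for $F$ and for $F^{-1}$ shows that \eqref{eq.special} holds on at least half of the component.

A point outside $\Omega$ is singular, or forms a bad pair with every $v$, or has an interval coordinate within $5K^{-\e}$ of $\{0,1\}$. By Proposition~\ref{p.tail} and Lemma~\ref{l.cost}(1), the frequency of such points along almost every orbit is at most $\eta+\kappa+O(K^{-\e})\le3\kappa$. Since $3\kappa(2N+1)<1/2$, the lemma follows.
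\end{proof}

\begin{Lemma}\label{l.local}
There is $C_1\ge1$, depending only on $d$ and $C_0$, with the following property when $aN\ge2C_1$. For every special $x$, the unstable manifold contains a $C^1$ graph $W^u_{loc}(x)$ through $x$ over $\{|z^+-x^+|\le K^{-C_1}\}$, with Lipschitz constant at most $K^{-2\e}$. The stable manifold contains a $C^1$ graph $W^s_{loc}(x)$ through $x$ over $\{|z^--x^-|\le K^{-C_1}\}$, with Lipschitz constant at most $K^{2\e}$.
\end{Lemma}

\begin{proof}
Let $x_n=F^nx$ and $\varphi_n=\varphi(x_n)$. At $x_n$ take coordinates $z_1,\dots,z_d$ along $e(x_n)$, its normal in the leaf, and the axes of $y$ and $w$, in this order. Then $DF(x_n)$ is upper triangular. Put $\varsigma_i=1$ for $e$ and the expanded axes, and $\varsigma_i=-1$ for the others. Since $\det A\le1$, the diagonal entries $\mu_{n,i}$ satisfy
\[
\varsigma_i\log|\mu_{n,i}|\ge\tfrac34a\log K-\varphi_n .
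\]
Define $\sigma_n$ for $n\in\ZZ$ by $\sigma_0=0$ and $\sigma_{n+1}=\sigma_n+\varphi_n$, and put $E_n=K^{24\e(|n|+1)}$. By \eqref{eq.special}, both $e^{|\sigma_n|}$ and $e^{\varphi_n}$ are at most $E_n$. On the ball of radius $1/(K^{C_0}E_n)$ about $x_n$, the first two derivatives of $F$ are $O(K^{C_0}E_n)$. Introduce the coordinates
\[
\tilde z_i=e^{\varsigma_i\sigma_n}\,Y_n^{\,d+i}\,z_i,\qquad Y_n=K^{C_0+3}E_n^3 .
\]
The ratio $(Y_{n+1}/Y_n)^{d+i}$ lies between $K^{-144d\e}$ and $K^{144d\e}$. So the new diagonal entries have modulus at least $K^{a/2}$ if $\varsigma_i=1$, and at most $K^{-a/2}$ if $\varsigma_i=-1$. The other entries are $O(K^{C_0+1}E_n^3/Y_n)$. The second derivatives on the unit ball are $O(K^{C_0+1}E_n^4/Y_n^2)$. Both quantities are $O(K^{-2})$.

The Hadamard--Perron theorem \cite[\S6.2]{KH} applies to this uniformly hyperbolic sequence of maps. It gives unstable and stable discs of radius $1/2$ in the new coordinates. Their distances and tangent vectors are contracted by $K^{-a/3}$ at each backward, respectively forward, step.

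The scale factors are at least $1$ for every $n$, and at most $K^{2d(C_0+4)}$ for $n=0$. Put $C_2=2d(C_0+4)+1$. In the original coordinates, $n$ steps multiply distances and tangent vectors by at most $K^{C_2-an/3}$. The boundaries of the discs are at distance at least $K^{-C_2}$ from $x$.

Take a point of the unstable disc within $K^{-C_2-1}$ of $x$. For $0\le n\le N$ its $n$-th preimage lies in $D(x_{-n})$. By Lemma~\ref{l.cone}(2), a vertical tangent vector would grow by $K^{aN/2}$ in the norm $\|\cdot\|$ after $N$ backward steps. This is impossible if $aN\ge2(C_2+2)$. So all tangent vectors there are horizontal. In the same way, Lemma~\ref{l.cone}(1) shows that the nonzero tangent vectors of the stable disc within $K^{-C_2-1}$ of $x$ are vertical. Hence the discs contain the required graphs, with $C_1=C_2+2$.
\end{proof}

We now fix $N=\lceil2(C_1+1)/a\rceil+1$.

\begin{Proposition}\label{p.erg}
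The map $F$ is ergodic on $\Delta_k$.
\end{Proposition}

\begin{proof}
Let $\mathcal A$ and $\mathcal A'$ be ergodic components. Choose a special $x\in\mathcal A$ as in (p$_2$). Let $\mathcal S$ be the set of special points generic for $\mathcal A'$, and let $x'\in\mathcal S$ be a density point of $\mathcal S$.

By Lemma~\ref{l.cone}(1), each iterate multiplies the radius of the graph $W^u_{loc}(x)$ by at least $K^{a/2}$, until it crosses the box. So $F^{N-1}(W^u_{loc}(x))$ contains a horizontal graph in $D(F^{N-1}x)$. Lemma~\ref{l.chain} joins $F^{N-1}x$ to $F^{-(N-1)}x'+j$ for two consecutive integers $j$. Fix one of them, and continue the chain along the true orbit up to $x'+j$.

By Lemma~\ref{l.graph}, some iterate of $W^u(x)$ contains a horizontal graph $W$ in $D(x'+j)$, given by a function $g$ with Lipschitz constant at most $K^{-a/2}$. Let $z\in W$ be the point with $z^+=(x'+j)^+$. The vector $z-(x'+j)$ is zero or vertical. Applying Lemma~\ref{l.cone}(2) to the last $N-1$ steps gives
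\[
\|z-(x'+j)\|\le K^{-a(N-1)/2}\le K^{-C_1-1}.
\]

Let $x''\in\mathcal S+j$ be within $K^{-C_1-1}$ of $x'+j$, and let $W^s_{loc}(x'')$ be the graph of $g^s$. The map $g\circ g^s$ has Lipschitz constant at most $K^{2\e-a/2}$ on the ball of radius $K^{-C_1}$ about $x''^-$. It moves the centre by at most $3K^{-C_1-1}$, so it has a fixed point. Thus $W^s_{loc}(x'')$ meets $W$, and the bounds on the slopes show that it does so transversally.

By (p$_3$), a subset of $W$ of positive measure is generic for $\mathcal A'+j$. By (p$_2$) we conclude that $\mathcal A=\mathcal A'+j$. As this holds for two consecutive integers, $\mathcal A'+1=\mathcal A'$, and therefore $\mathcal A=\mathcal A'$.
\end{proof}

Propositions~\ref{p.cont} and~\ref{p.erg} prove Theorem~\ref{t.model}.

\section{Flexibility}\label{s.flex}

In this section we prove Theorem~\ref{t.flex}. There are three cases.

\subsection{Nonzero exponents in dimension at least three}
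Replacing $f$ by $f^{-1}$ changes the spectrum to $(-\xi_d,\dots,-\xi_1)$. So we may assume that $\xi_1+\xi_d\le0$ and use the family $F_t$. By Theorem~\ref{t.model},
\[
\lambda(t_0-\eta)<t_0\log K=T\xi_2<\lambda(t_0+\eta).
\]
By continuity there is $t$ with $\lambda(t)=T\xi_2$.

The derivative of $F_t$ is block triangular, so its spectrum is the union of the spectra of the diagonal blocks. The transverse block contributes $T\xi_1,T\xi_3,\dots,T\xi_{d-1}$. The mean of $\log\det A_t$ is $T(\xi_2+\xi_d)$, so $A_t$ contributes $T\xi_2$ and $T\xi_d$. Thus $\boldsymbol\lambda(F_t)=T\xi$.

Let $f$ be given by Theorem~\ref{t.real}. By \eqref{eq.abramov} and \eqref{eq.mean} we have $\boldsymbol\lambda(f)=\xi$. All positive powers of $f$ are ergodic and no exponent vanishes, so $f$ is Bernoulli by Pesin's spectral decomposition theorem \cite{P,BP}.

\subsection{A zero exponent in dimension at least three}
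Remove one zero from $\xi$ to get $\zeta\in\RR^{d-1}$. Take $B=B_{\zeta,T}$ on $Q=I^{d-1}$, $\ell=5$ and $H_1=H_2=0$. Then $F(s,q)=(s-\tau(q),Bq)$ has spectrum $T\xi$ for every $\tau$ as in (r$_1$). If $\xi=0$, take any such $\tau$. The flow is ergodic because $B$ is, and so its time-$s$ map is ergodic for all but countably many $s$.

Suppose now that $\xi\ne0$. We need $\tau$ with $\int\tau=5T$ for which $F$ is ergodic. We claim that there is a smooth $\phi$, with zero mean and compact support in $Q_*$, such that $e^{ib\phi}$ is a measurable coboundary for only countably many $b\in\RR$.

View $B$ as the product of a Bernoulli shift and a translation, with points $(\omega,z)$. Let $\jmath$ exchange the symbols $\omega_0$ and $\omega_1$. It preserves the measure. The series
\[
\mathcal D=\sum_{n\in\ZZ}\big(\phi\circ B^n-\phi\circ B^n\circ\jmath\big)
\]
converges uniformly, so $\mathcal D$ is continuous on the symbolic space. Suppose that $e^{ib\phi}=(g\circ B)/g$ with $|g|=1$. Approximating $g$ by functions of $z$ and finitely many symbols, we see that $(g\circ B^n\circ\jmath)/(g\circ B^n)\to1$ in measure as $n\to\pm\infty$. Hence $e^{ib\mathcal D}\equiv1$. So it is enough to have $\mathcal D\not\equiv0$.

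Take three distinct symbols that use neither the first nor the last branch of any elementary baker factor. On sequences in these symbols the coding is injective and avoids the boundaries of the pieces. Let $\omega$ have the first symbol everywhere except at the positions $0$ and $1$, where it has the other two. The shift orbits of $\omega$ and $\jmath\omega$ are disjoint, and they accumulate only at a fixed point. We can therefore choose $\phi$ with zero mean, equal to $1$ at some $(\omega,z)\in Q_*$, and vanishing above all other points of the two orbits. Then $\mathcal D(\omega,z)=1$, which proves the claim.

Let $\chi$ be the cutoff of Subsection~\ref{ss.model}, with $\delta_0$ small and $\chi=1$ on the support of $\phi$. Put
\[
\tau_c=n_0\chi+25(1-\chi)\tau_0+c\phi,
\]
with the constant $n_0$ chosen so that $\int\tau_c=5T$. Condition (r$_1$) holds for small $|c|$. If $F$ is not ergodic, Fourier expansion in $s$ shows that $e^{2\pi ik\tau_c/5}$ is a coboundary for some integer $k\ne0$. If this happens for $c$ and $c'$ with the same $k$, then $e^{2\pi ik(c-c')\phi/5}$ is a coboundary. By the claim, $F$ is ergodic for all but countably many small $c$. Theorem~\ref{t.real} now gives the required flow.

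\subsection{Surfaces}
For $\xi=(0,0)$ the result is known; see \cite{AK,An} and \cite[\S1.2]{BKR}. For $\xi_1>0$ we vary the slow-down in Katok's construction \cite{K}, which we now recall; see also \cite{BP}.

One starts with a hyperbolic automorphism $G_0$ of $\TT^2$ which fixes the four points of order at most two. In eigencoordinates $(s_1,s_2)$ near each of them, $G_0$ is the time-one map of a field $V_0=\lambda_0(s_1,-s_2)$. Fix a small $r_0>0$. Call $\psi\colon[0,\infty)\to[0,1]$ \emph{admissible} if it is continuous, smooth away from $0$, and
\[
\psi(0)=0,\qquad\psi'>0\ \text{ on }(0,r_0),\qquad\psi=1\ \text{ on }[r_0,\infty),\qquad\int_0^{r_0}\frac{d\varrho}{\psi(\varrho)}<\infty .
\]
Near the four points replace $G_0$ by the time-one map of $\psi(\varrho)V_0$, where $\varrho=s_1^2+s_2^2$. The resulting map $G_\psi$ preserves the finite measure $\nu_\psi$ with density $1/\psi$ near these points and $1$ elsewhere. Katok proved the following.
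\begin{enumerate}
\item[(k$_1$)] $G_\psi$ is Bernoulli, has nonzero exponents, and maps the cone $\{|v_2|\le|v_1|\}$ into itself.
\item[(k$_2$)] Given $M$, there are an admissible $\psi_0$ and a diffeomorphism from the quotient by $\pm\mathrm{id}$ of the four times punctured torus onto an open full measure subset of $M$. It takes $\nu_{\psi_0}$ to a multiple of $m$, and $G_{\psi_0}$ to the restriction of a $C^\infty$ diffeomorphism of $M$.
\end{enumerate}

Let $\mathcal P$ be the set of admissible $\psi$ that agree with $\psi_0$ near $0$. For $\psi\in\mathcal P$ nothing changes near the four points. So the same conjugacy gives a $C^\infty$ Bernoulli diffeomorphism $f_\psi$ of $M$ preserving a smooth area. By Moser's theorem it is smoothly conjugate to an element of $\Diff^\infty_m(M)$. Let $\lambda(\psi)$ be its positive exponent. The set $\{1/\psi:\psi\in\mathcal P\}$ is convex. The total mass $|\nu_\psi|$ is unbounded on it, because $1/\psi_0$ is unbounded.

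We first show that $\lambda(\psi)$ is continuous along segments of this convex set. Almost every backward orbit enters infinitely often the open set where all the maps equal $G_0$. Each visit contracts the Hilbert metric of the cone by a fixed factor, and the other steps do not expand it. So the images of the cone along the past orbit shrink to the unstable line $E_\psi(x)$. Each finite image depends continuously on the parameter. Hence $E_\psi$ is continuous in measure. Along a segment, $f_\psi$ varies continuously in the $C^1$ topology and its invariant density varies continuously in the uniform norm. Bounded convergence gives the continuity of $\lambda(\psi)$, which is the mean of $\log\|Df_\psi|E_\psi\|$.

Next, the flow of $\psi V_0$ preserves $\nu_\psi$, and $\|D(\psi V_0)\|\le C(\psi+\varrho\psi')$. Gronwall's inequality, integration by parts and Jensen's inequality give
\[
\int\log\|DG_\psi^{\pm1}\|\,d\nu_\psi\le C+C\int_0^{r_0}\frac{\varrho\psi'}{\psi}\,d\varrho
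=C+C\int_0^{r_0}\log\frac1\psi\,d\varrho\le C'\big(1+\log|\nu_\psi|\big),
\]
with constants independent of $\psi$. In particular the exponent may be computed on the torus, and $\lambda(\psi)\le C'(1+\log|\nu_\psi|)/|\nu_\psi|$. This can be made arbitrarily small.

So $\lambda(\psi)$ takes every value in $(0,\lambda(\psi_0)]$. Choose an integer $n\ge1$ and $\psi\in\mathcal P$ with $\lambda(\psi)=\xi_1/n$. Then $f_\psi^n$ is Bernoulli and has spectrum $(\xi_1,-\xi_1)$. This completes the proof of Theorem~\ref{t.flex}.

\end{document}
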